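\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{problem}[definition]{Problem}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\bP{\mathbf{P}}
\def\bQ{\mathbf{Q}}
\def\bE{\mathbf{E}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\vol{{\rm vol}}
\def\Diff{{\rm Diff}}

\title[Bernoulli property for typical smooth systems]
{The Bernoulli property for typical smooth systems with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

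\begin{abstract}
We prove that for almost every smooth volume preserving diffeomorphism of a closed manifold, in the sense of prevalence, the set of points with a positive Lyapunov exponent splits into countably many sets of positive volume, on each of which a power of the map is Bernoulli. The same holds for symplectic diffeomorphisms. Nothing is assumed about the other exponents, about domination, or about accessibility. In particular, for almost every system:
\begin{itemize}
\item each ergodic component of positive entropy has positive volume;
\item if the entropy is positive, then weak mixing, mixing, the $K$ property and the Bernoulli property are equivalent.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\part{Results}

\section{Typical chaotic systems}
\label{ScIntro}

A smooth volume preserving diffeomorphism without zero Lyapunov exponents has a simple measurable structure. By Pesin's theorem \cite{Pes} it has at most countably many ergodic components, and each of them is Bernoulli up to a finite period. Once zero exponents are allowed, positive entropy gives no such control. The product of an Anosov map with the identity has a continuum of ergodic components. Its product with an irrational rotation is totally ergodic but not weakly mixing. There are also diffeomorphisms which are $K$ but not Bernoulli \cite{Kat, Rud, KRHV}. Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} showed that the Bernoulli property can fail even for a $K$ system which satisfies the central limit theorem and mixes at a prescribed polynomial rate. They proposed to determine which combinations of ergodic properties can occur in smooth dynamics.

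All these examples are products or skew products, and one may ask if their behavior can be met in a system chosen at random. We prove that it cannot. For almost every smooth conservative system, the conclusion of Pesin's theorem holds wherever at least one exponent is positive.

Let $M$ be a closed manifold of dimension $d\geq 2$ and let $\mu$ be a probability measure on $M$ with a smooth positive density. For a diffeomorphism $f$ preserving $\mu$ put
$$\cP=\cP(f)=\Big\{x:\ \lim_{t\to\infty}\frac1t\ln\|Df^t(x)\|>0\Big\}.$$
If $f$ is $C^2$, then by Pesin's entropy formula $\cP$ is, up to a null set, the union of the ergodic components of positive entropy.

\begin{definition}
The map $f$ has a {\em Bernoulli decomposition} if, up to a null set, $\cP$ is a disjoint union of at most countably many sets $\Lambda_i$ of positive measure which are permuted by $f$, and $f^{p_i}|_{\Lambda_i}$ is isomorphic to a Bernoulli shift, where $p_i$ is the least period of $\Lambda_i$.
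\end{definition}

The group $\Diff^\infty_\mu(M)$ of $C^\infty$ diffeomorphisms preserving $\mu$ has no Haar measure. The usual substitute for ``almost every'' is {\em prevalence} \cite{Chr, HSY}: one asks for a single probability measure all of whose translates give full mass to the property in question. This is the form of our main result.

\begin{theorem}
\label{ThMain}
(a) Every neighborhood of the identity in $\Diff^\infty_\mu(M)$ carries a compactly supported probability measure $\bP$ with the following property. For every $C^2$ diffeomorphism $f_0$ preserving $\mu$ and for $\bP$-almost every $\Phi$, the map $f=\Phi\circ f_0$ has a Bernoulli decomposition.

(b) If $\mu$ is the normalized volume of a symplectic form, then $\bP$ can be chosen to be carried by symplectic diffeomorphisms.
\end{theorem}

Below, ``almost every $f$'' has the meaning given to it by Theorem \ref{ThMain}. In particular the maps with a Bernoulli decomposition are $C^\infty$ dense, both among volume preserving and among symplectic diffeomorphisms.

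\begin{corollary}
\label{CrMain}
Almost every $f$ has the following properties.

(a) Almost every orbit in $\cP$ is equidistributed in a set of positive volume. Every measurable first integral takes only countably many values on a subset of full measure of $\cP$.

(b) If $h_\mu(f)>0$ and all powers of $f$ are ergodic, then $f$ is Bernoulli. Hence, if $h_\mu(f)>0$, the properties of weak mixing, mixing, $K$ and Bernoulli are equivalent.
\end{corollary}

\begin{proof}
The orbit of each $\Lambda_i$ is an ergodic component, which gives (a). In (b) we have $\mu(\cP)>0$, and ergodicity of $f^{p_1}$ forces $\mu(\Lambda_1)=1$ and $p_1=1$.
\end{proof}

Theorem \ref{ThMain} describes the dynamics on $\cP$. It does not say that $\mu(\cP)>0$, nor that the remaining exponents are non-zero. We return to these points in Section \ref{ScQuestions}.

\section{Frozen random perturbations}
\label{ScModel}

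The measure $\bP$ is the law of an infinite composition of small local translations, performed at a sparse sequence of scales. The translations are drawn once and are then used at every step of the iteration.

\subsection{Grids}
Take a smooth triangulation of $M$ so fine that each closed simplex lies in a chart in which $\mu$ is a constant multiple of Lebesgue measure. In case (b) we use Darboux charts. Let $U_1,U_2,\dots$ be the open $d$-simplices. For $x\in U_i$ and a small vector $v$, the sum $x+v$ is taken in the chart of $U_i$.

The {\em grid} $\cQ_N$ is the partition obtained by cutting each $U_i$ into the dyadic cubes of side $2^{-N}$ of its chart. We write $\cQ_N(x)$ for the atom containing $x$. The grids increase to the partition into points, $\cQ_N$ has at most $C2^{dN}$ atoms, and
\begin{equation}
\label{Bdry}
\mu\big(x:\ d(x,\partial \cQ_N)\leq\eps\big)\leq C2^N\eps .
\end{equation}

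\subsection{Layers}
Put
$$n_k=2^{2^k},\qquad a_k=2^{-n_k^2},$$
so that $n_{k+1}=n_k^2$. The {\em cells of level $k$} are those atoms of $\cQ_{n_k}$ which are whole cubes. The {\em core} of a cell consists of its points at distance at least $2^{-n_k}/n_k$ from its boundary. The cores cover $M$ up to a set of measure $C/n_k$.

Let $c$ be a cell, let $y$ be the coordinate centered in $c$, and let $\chi$ be a standard cutoff which vanishes near $\partial c$ and equals $1$ within distance $2^{-n_k}/(2n_k)$ of the core. For $v\in[-a_k,a_k]^d$ the vector field
$$V_i=\frac1{d-1}\sum_j\partial_j\big(\chi\cdot(v_iy_j-v_jy_i)\big)$$
is divergence free and equals $v$ where $\chi$ is locally equal to $1$. In case (b) we instead multiply the linear Hamiltonian of the field $v$ by $\chi$. The time one map is supported in $c$. On the core it is the translation by $v$, and its inverse is the translation by $-v$.

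Let $\omega=(\omega_c)$ be independent vectors indexed by the cells of all levels $k\geq k_*$, with $\omega_c$ uniform in $[-a_k,a_k]^d$ for $c$ of level $k$. The {\em layer} $\Phi_k$ acts in each cell $c$ of level $k$ as the above time one map with $v=\omega_c$, and is the identity elsewhere. Its $C^r$ distance to the identity is at most $C_ra_k(n_k2^{n_k})^{r+1}$. Hence
$$\Phi=\lim_{k\to\infty}\Phi_k\circ\dots\circ\Phi_{k_*}$$
exists in $C^\infty$, depends continuously on $\omega$, and is as close to the identity as we wish if $k_*$ is large. We let $\bP$ denote the law of $\omega$ and also that of $\Phi$.

From now on $f=\Phi\circ f_0$ and $x_t=f^tx$. For each $k$ we can write
\begin{equation}
\label{Split}
f=\Psi'\circ\Phi_k\circ\Psi,
\end{equation}
where $\Psi,\Psi'$ preserve $\mu$, are bi-Lipschitz uniformly in $k$ and $\omega$, and do not depend on the layer $k$.

\section{Finite memory and the Bernoulli property}
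\label{ScFM}

\subsection{The two steps of the proof}
If $X,Z$ are functions on $M$ with finitely many values and $R\subset M$, we write $[X,Z]_R$ for their joint distribution under the unnormalized measure $\mu|_R$. Distributions are compared in the $\ell^1$ norm. If $\kappa$ is a Markov kernel from the values of $Y$ to the values of $Z$, then $\kappa[X,Y]_R$ is obtained by applying $\kappa$ to the coordinate $Y$.

\begin{definition}
\label{DefFM}
The map $f$ has {\em finite memory} if for each $\eta>0$ there are $b,j,L\in\N$ with the following property. For arbitrarily large $N\in25\N$ there are $m\in[N,LN]$ and a Markov kernel $\kappa$ such that
\begin{equation}
\label{EqFM}
\Big\|\big[\cQ_N(x_{-m}),\cQ_N(x_m)\big]_\cP-\kappa\big[\cQ_N(x_{-m}),\cQ_b(x_j)\big]_\cP\Big\|\leq\eta .
\end{equation}
\end{definition}

Here the positions at times $-m$ and $m$ are measured with exponential precision. The definition says that the first influences the second only through a finite partition which does not depend on $m$.

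\begin{theorem}
\label{ThFM}
For every $f_0$ as in Theorem \ref{ThMain} and for $\bP$-almost every $\Phi$, the map $\Phi\circ f_0$ has finite memory.
\end{theorem}

\begin{theorem}
\label{ThB}
A $C^2$ diffeomorphism which preserves $\mu$ and has finite memory has a Bernoulli decomposition.
\end{theorem}

Theorem \ref{ThMain} follows at once from these two results. They are proven in Parts \ref{PtFM} and \ref{PtB} respectively.

The idea behind Theorem \ref{ThFM} is as follows. Consider the orbits which join two given tiny cubes. Because the entropy is positive, at a typical intermediate time these orbits are spread over many cells of a given level, and they do not visit those cells at other times. By the law of large numbers, the frozen translations in these cells then act like a fresh random kick. A kick erases all information below its own scale, so we can replace the cubes by coarser cubes which are closer in time. We repeat this until a fixed scale is reached.

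The main difficulty is that $\cP$ may contain sticky regions, which orbits leave at no known rate. So the probabilities that the individual steps fail need not be summable. We prove instead that almost every orbit fails at only finitely many levels, and then discard the failing orbits by a stopping rule.

\subsection{Previous results}
Known proofs of the Bernoulli property for smooth systems go back to Ornstein and Weiss \cite{OW73}. They need either non-zero exponents, as in \cite{Pes}, or some control of the center direction. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that exponential mixing is a sufficient control. See \cite{DQ} for recent results on skew products, and \cite{TZ} for exponential mixing near time one maps of generic conservative Anosov flows in dimension three. Accessible center bunched partially hyperbolic maps are $K$ by \cite{BW}, and accessibility is open and dense when the center is one dimensional \cite{RRU}. It is asked in \cite{DKRH} whether accessibility implies the Bernoulli property.

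The closest general result is due to Avila, Crovisier and Wilkinson \cite{ACW}. They showed that a $C^1$ generic conservative diffeomorphism of positive entropy is ergodic and has non-zero exponents. Their perturbations are small only in $C^1$, and ergodicity is not dense in high regularity because of KAM theory. To our knowledge, Theorem \ref{ThMain} is the first result on the ergodic components of typical diffeomorphisms which holds in high regularity, in all dimensions, and without a dominated splitting.

Perturbations with infinitely many independent parameters were used by Kaloshin and Hunt \cite{KH} to count periodic points, and by Tsujii \cite{Tsu} to construct physical measures for partially hyperbolic endomorphisms of surfaces. This setting differs from that of random dynamical systems, such as \cite{BXY}, where the noise is renewed at every step.

Several of our tools have known ancestors. Averaging over a small part of a frozen environment is familiar from Wegner's estimate \cite{Weg}. The bound on repeated words in Section \ref{ScFail} is of the type found in \cite{OW93}. Lemma \ref{LmMoving} is an elementary case of the theory of moving averages \cite{BJR}. Lemma \ref{LmLeaf} is a version of the finite time center stable holonomy of \cite{DKRH}, and the plan of deducing the Bernoulli property from equidistribution at exponentially small scales comes from the same paper.

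\subsection{Examples}

\subsubsection{Dominated splittings}
Suppose that $f_0$ has a dominated splitting and that $\bP$ is supported close enough to the identity. Then $f$ also has a dominated splitting. Its exponents sum to zero and are not all equal, so $\mu(\cP)=1$. Thus, almost surely, the whole manifold splits into at most countably many pieces which are Bernoulli up to a period. This covers all partially hyperbolic maps, whatever the center dynamics.

\subsubsection{$K$ systems}
By Corollary \ref{CrMain}(b), the diffeomorphisms which are $K$ but not Bernoulli form a null set. Together with \cite{BW}, this shows that an accessible center bunched partially hyperbolic map is Bernoulli unless it belongs to that null set.

\subsubsection{Symplectic maps}
On the basis of numerical experiments, Froeschl\'e \cite{Fro} suggested that a chaotic orbit of a general Hamiltonian system obeys no conservation law other than that of energy. Corollary \ref{CrMain}(a) proves a measure theoretic version of this for almost every symplectic map.

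\section{Related questions}
\label{ScQuestions}

Our argument bypasses the zero exponents and does not remove them.

\begin{problem}
Does almost every $f$ have only non-zero exponents almost everywhere on $\cP(f)$?
\end{problem}

Without a dominated splitting we also have no lower bound on the size of $\cP(f)$.

\begin{problem}
Suppose that $h_\mu(f_0)>0$. Does $\bP\big(h_\mu(\Phi\circ f_0)>0\big)$ tend to $1$ as $k_*\to\infty$?
\end{problem}

Finally, the quantitative properties studied in \cite{DDKN} depend on how fast orbits leave sticky regions, and Theorem \ref{ThMain} gives no information about this.

\begin{problem}
When does the central limit theorem hold on the components $\Lambda_i$ of a typical map?
\end{problem}

\part{Finite memory}
\label{PtFM}

In this part we fix a grid $\beta$, which will be chosen in Section \ref{ScInduction}. Constants $C$ may depend on $M$, $f_0$ and $\beta$, but not on $k$ or $\omega$. For functions $w,D$ with finitely many values, $\mu(w|D)$ is the function whose value at $x$ is $\mu\big(w=w(x)\,|\,D=D(x)\big)$. The same notation is used for conditioning on a $\sigma$-algebra.

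\section{Inserting a random kick}
\label{ScKick}

Fix a level $k$ and write $n=n_k$ and $\ell=\ell_k=\sqrt{n_k}$. The {\em word at time $t$} is
$$w_t=\big(\beta(x_t),\dots,\beta(x_{t+\ell-1})\big).$$

A {\em configuration of level $k$} consists of times $0<t<t'\leq n^{15}$ and of data $D=(X,Z)$ of the following form. The function $Z$ is the atom of $x_{t'}$ in some grid. The function $X$ is a finite list of grid atoms of points $x_i$ with $-n^{15}\leq i\leq0$, and this list includes $\cQ_n(x_0)$. We also allow the mirror image, in which all times change sign. For a configuration we put $Y=\cQ_{n^3}(x_t)$ and define the {\em failure set}
$$F(A)=\big\{w_i=w_t\text{ for some }i\neq t,\ |i|\leq n^{15}\big\}\cup\big\{\mu(w_t|D)>n^{-A}\big\}.$$

\begin{lemma}
\label{LmKick}
Fix a configuration and all layers except the layer $k$. Let $\bE_k$ be the expectation over that layer. Let $R$ be a fixed union of atoms of $\cQ_n$. Then there is a Markov kernel $\kappa$, depending on $\omega$, such that
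$$\bE_k\big\|[X,Z]_R-\kappa[X,Y]_R\big\|\leq6\,\bE_k\,\mu\big(R\cap F(68)\big)+\frac Cn .$$
\end{lemma}

\begin{proof}
We treat $t>0$. For $t<0$ the argument is the same, with $f^{-1}=\Psi^{-1}\circ\Phi_k^{-1}\circ\Psi'^{-1}$ in place of \eqref{Split}.

\smallskip
{\bf Step 1. The kick.}
Say that the step $i$ of the orbit, $-n^{15}\leq i<n^{15}$, {\em uses} a cell $c$ of level $k$ if $\Psi(x_i)\in c$. The orbit depends on the layer $k$ only through the vectors $\omega_c$ of the cells it uses. Let $c(x)$ be the cell whose core contains $\Psi(x_t)$. It is defined outside a set of measure $C/n$.

If $c(x)$ is defined, we form the {\em kicked orbit} by replacing $x_{t+1}$ with $\Psi'(\Psi(x_t)+v)$ and continuing with $f$. Here $v$ is a new uniform vector in $[-a_k,a_k]^d$. Otherwise we leave the orbit unchanged. Let $P$ and $\tilde P$ be the distributions of $D$ for the true and for the kicked orbit. They have the same $X$-marginal.

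If two points have the same value of $Y$ and $c(\cdot)$ is defined for both, then the laws of their kicked positions differ by at most $C2^{-n^3}/a_k$. Hence there is a kernel $\kappa$ with $\|\tilde P-\kappa[X,Y]_M\|\leq C/n$. Since $R$ is determined by $X$, it suffices to prove that
\begin{equation}
\label{OneSide}
\bE_k\sum_{D\subset R}\big(P(D)-\tilde P(D)\big)_+\leq3\,\bE_k\,\mu\big(R\cap F(68)\big)+\frac Cn .
\end{equation}
In this proof we identify a value of $D$ with the set on which it is taken.

\smallskip
{\bf Step 2. Independence.}
Call $x$ {\em isolated} if $c(x)$ is defined and is used by no step other than $t$. Let $p=n^{-17}$. Let $S$ be a random set of cells, independent of $\omega$, which contains each cell independently with probability $p$. For $c\in S$ put
$$\xi_c(D)=\mu\big(x\in D:\ c(x)=c,\text{ and no step other than $t$ uses a cell of }S\big).$$
This number depends only on $\omega_c$ and on the vectors of the cells outside $S$. So, given $S$ and the latter vectors, the variables $\xi_c(D)$, $c\in S$, are independent. Let $\bar\xi_c(D)$ be the average of $\xi_c(D)$ over $\omega_c$.

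An orbit which is counted in $\xi_c(D)$ when $\omega_c=v$ avoids $S$ at all other steps. It is therefore an orbit kicked by $v$, whatever the actual vectors on $S$ are. Hence $\bar\xi_c(D)$ is at most the contribution of the set $\{c(x)=c\}$ to $\tilde P(D)$, and
$$\bE_S\,\frac1p\sum_{c\in S}\bar\xi_c(D)\leq\tilde P(D).$$
On the other hand, in $P'(D):=\bE_S\frac1p\sum_{c\in S}\xi_c(D)$ each isolated point of $D$ is counted with a weight between $1-2n^{15}p$ and $1$. Thus
\begin{equation}
\label{Iso}
0\leq P(D)-P'(D)\leq\mu(x\in D\text{ not isolated})+2n^{-2}P(D).
\end{equation}
For independent variables, symmetrization gives $\bE|\sum(\xi_c-\bar\xi_c)|\leq2\bE(\sum\xi_c^2)^{1/2}$. Let $m_c(D)=\mu(x\in D:\ c(x)=c)$. Since $\xi_c\leq m_c$, we get
$$\bE_k\big(P'(D)-\tilde P(D)\big)_+\leq\frac2p\,\bE_k\bE_S\Big(\sum_{c\in S}m_c(D)^2\Big)^{1/2}.$$
Call the pair $(D,c)$, and the points counted in $m_c(D)$, {\em heavy} if $m_c(D)>p^4P(D)$. The square root above is at most $p^2P(D)$ plus the sum of $m_c(D)$ over the heavy $c\in S$. The numbers $m_c(D)$ do not depend on $S$. Therefore
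\begin{equation}
\label{Heavy}
\bE_k\big(P'(D)-\tilde P(D)\big)_+\leq2p\,\bE_kP(D)+2\,\bE_k\,\mu(x\in D\text{ heavy}).
\end{equation}

\smallskip
{\bf Step 3. The exceptional orbits.}
By \eqref{Bdry}, outside a set of measure $C/n$ the cell $c(x)$ is defined and the points $x_t,\dots,x_{t+\ell-1}$ are at distance more than $2^{-n/2}$ from $\partial\beta$. Let $x$ be such a point. Every $y$ with $\Psi(y)\in c(x)$ is within $C2^{-n}$ of $x_t$. Since $\ell=\sqrt n$, for large $n$ the points $y$ and $x_t$ have the same word of length $\ell$. So if $x$ is not isolated, then $w_t$ occurs at another time, and if $x$ is heavy, then $\mu(w_t|D)>p^4=n^{-68}$. In both cases $x\in F(68)$. Summing \eqref{Iso} and \eqref{Heavy} over $D\subset R$ gives \eqref{OneSide}.
\end{proof}

\section{Positive entropy prevents failure}
\label{ScFail}

\subsection{One level}
In this subsection $\omega$ is fixed. Consider the integrable functions
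$$I^+=-\ln\mu\big(\beta(x_0)\,|\,\beta(x_i),\,i<0\big),\qquad I^-=-\ln\mu\big(\beta(x_0)\,|\,\beta(x_i),\,i>0\big).$$
By the Shannon--McMillan--Breiman theorem, their Birkhoff averages have the same limit $h_\beta(x)$, the entropy of the process $\beta$ on the ergodic component of $x$. As the grid $\beta$ is refined, the sets $\{h_\beta>0\}$ increase to $\cP$, up to a null set. For $h>0$ put
$$E_t(h)=\Big\{x:\ \sum_{i=t}^{t+\ell-1}I^+(x_i)\geq h\ell\ \text{ and }\ \sum_{i=t}^{t+\ell-1}I^-(x_i)\geq h\ell\Big\}.$$

\begin{lemma}
\label{LmFail}
Fix $A,h>0$ and let $k$ be large enough in terms of $A$ and $h$. Consider configurations of level $k$ with the same data $D$, in which $t$ runs over $W$ consecutive integers. Then
$$\frac1W\sum_t\mu\big(E_t(h)\cap F(A)\big)\leq\frac{2H(D)}{hW}+\frac2{h\ell}+\frac2n,$$
where $H(D)$ is the entropy of $D$.
\end{lemma}

\begin{proof}
Let $\cA_t$ be generated by the symbols $\beta(x_i)$, $i<t$. On $E_t(h)$ we have $\mu(w_t|\cA_t)\leq e^{-h\ell}$.

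If $i<t$, then the equation $w_t=w_i$ determines $w_t$, one symbol after another, from the symbols before time $t$. This remains true when the two words overlap. So $\mu(E_t(h)\cap\{w_t=w_i\})\leq e^{-h\ell}$. For $i>t$ the same bound follows from the condition on $I^-$. Hence repeated words contribute at most $2n^{15}e^{-h\ell}\leq1/n$.

Next let
$$\iota_t=\ln\frac{\mu(w_t|D,\cA_t)}{\mu(w_t|\cA_t)}.$$
Its mean is the conditional mutual information $H(D|\cA_t)-H(D|\cA_{t+\ell})$. The sum of these means over $t$ is at most $\ell H(D)$. Since $\int e^{-\iota_t}d\mu\leq1$, the negative part of $\iota_t$ has mean at most $1$. By the Markov inequality,
$$\frac1W\sum_t\mu\big(\iota_t>h\ell/2\big)\leq\frac{2H(D)}{hW}+\frac2{h\ell}.$$
At a point of $E_t(h)$ with $\iota_t\leq h\ell/2$ we have $\mu(w_t|D,\cA_t)\leq e^{-h\ell/2}\leq n^{-A-1}$. If also $\mu(w_t|D)>n^{-A}$, then $\mu(w_t|D,\cA_t)<\mu(w_t|D)/n$. Conditioning on $D$ and $\cA_t$ and summing over the words, we see that the last event has measure at most $1/n$.
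\end{proof}

\subsection{All levels}
\label{SSAll}
For each $k\geq k_*$ let $j_k^+,j_k^-$ be uniform integers in $[n_k^7,2n_k^7)$. These times are independent of each other and of $\omega$. Let $\bQ$ be the joint law of $\omega$, the times, and an independent point $x$ with law $\mu$. Put
$$Z_k^\pm=\cQ_{n_k^3}\big(x_{\pm j_k^\pm}\big).$$
We use two configurations of level $k$:
\begin{align}
\label{ConfP}
t&=j_k^+,& X&=\big(\cQ_{n_k}(x_0),\,Z_{k+1}^-\big),& Z&=Z_{k+1}^+,& Y&=Z_k^+;\\
\label{ConfM}
t&=-j_k^-,& X&=\big(\cQ_{n_k}(x_0),\,(Z_i^+)_{i\leq k}\big),& Z&=Z_{k+1}^-,& Y&=Z_k^-.
\end{align}
In both of them $t$ is independent of the times which define $D$, and $H(D)\leq Cn_k^6$. Let $F_k(A)$ be the union of their failure sets, and put $F_k=F_k(68)$.

Let $\cG_k$ be the $\sigma$-algebra generated by all the times, by the layers of level less than $k$, and by $\cQ_{n_k}(x)$. These $\sigma$-algebras increase to the whole $\sigma$-algebra.

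We have no summable bound on the measure of the complement of $E_t(h)$ in $\{h_\beta>2h\}$. The next lemma, proven in Section \ref{ScMoving}, takes the place of such a bound.

\begin{lemma}
\label{LmMoving}
Let $I\geq0$ be integrable, let $\bar I$ be the limit of its Birkhoff averages, and let $t_k$ be integers with $|t_k|\leq n_k^{15}$. Then for almost every $x$
$$\liminf_{k\to\infty}\frac1{\ell_k}\sum_{i=t_k}^{t_k+\ell_k-1}I(x_i)\geq\frac{\bar I(x)}2 .$$
\end{lemma}

\begin{lemma}
\label{LmSum}
$\sum_k\bQ(F_k|\cG_k)<\infty$ almost everywhere on the set $\{h_\beta>0\}$.
\end{lemma}

\begin{proof}
Fix $h>0$. By Lemma \ref{LmFail} with $W=n_k^7$, for either configuration the probability of $E_t(h)\cap F(70)$ is $O(1/\ell_k)$, which is summable. By Lemma \ref{LmMoving}, almost every point with $h_\beta>2h$ lies in the corresponding sets $E_t(h)$ for all large $k$. Hence, almost everywhere on $\{h_\beta>0\}$, only finitely many of the events $F_k(70)$ occur.

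Next we approximate these events by adapted ones. Mark a point in each atom of $\cQ_{n_{k+5}}$. Let $\hat x_i$ be the orbit of the marked point of $\cQ_{n_{k+5}}(x)$ under the map obtained from $f$ by deleting the layers of level at least $k+5$. Since $n_{k+5}=n_k^{32}$, for large $k$ we have
$$d(x_i,\hat x_i)\leq2^{-n_k^{31}}\qquad\text{for }|i|\leq2n_k^{15}.$$
The data and the words involve only grids $\cQ_N$ with $N\leq n_k^6$. So by \eqref{Bdry} they are the same for the two orbits, outside a set of measure $\gamma_k=2^{-n_k^{30}}$.

If two distributions differ by $\gamma$ in $\ell^1$, then their ratio lies in $[1/2,2]$ outside a set of mass $2\gamma$. We apply this to $(w_t,D)$ and to $D$. It follows that $\mu(w_t|D)$ and its analogue for $\hat x$ agree up to a factor $4$, outside a set of measure $C\gamma_k$. Define $\hat F_k$ in the same way as $F_k(69)$, but using the orbits $\hat x$. Then $\hat F_k\in\cG_{k+5}$ and, up to sets of measure $C\gamma_k$,
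$$F_k\subset\hat F_k\subset F_k(70).$$
So only finitely many $\hat F_k$ occur, almost everywhere on $\{h_\beta>0\}$. Apply L\'evy's conditional Borel--Cantelli lemma \cite[\S 12.15]{Wil} to each residue class of $k$ modulo $5$. It shows that $\sum_k\bQ(\hat F_k|\cG_k)<\infty$ almost everywhere on the set where only finitely many $\hat F_k$ occur. Since $\sum_k\bQ(F_k\setminus\hat F_k)<\infty$, the lemma follows.
\end{proof}

\section{Induction on scales. Proof of Theorem \ref{ThFM}}
\label{ScInduction}

Fix $\eta>0$. In this section the constants in $O(\eta)$ are absolute, and $\bE$ is the expectation over $\omega$ and the times.

\subsection{The stopping rule}
Choose the grid $\beta$ and $h>0$ so that the subset $\cP'=\{h_\beta\geq3h\}$ of $\cP$ satisfies $\bQ(\cP\setminus\cP')\leq\eta$. Put $e_k=\bQ(F_k|\cG_k)$. By Lemma \ref{LmSum}, for large $k_0$ there is $R\in\cG_{k_0}$ with
$$\bQ(R\,\triangle\,\cP')\leq\eta,\qquad\bQ\Big(\cP'\cap\Big\{\sum_{k\geq k_0}e_k>\eta\Big\}\Big)\leq\eta,\qquad\sum_{k\geq k_0}\frac C{n_k}\leq\eta,$$
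where $C$ is the constant of Lemma \ref{LmKick}. For $k\geq k_0$ define
$$R_k=R\cap\Big\{\sum_{i=k_0}^ke_i\leq\eta\Big\}\in\cG_k .$$
These sets decrease, and
\begin{equation}
\label{Stop}
\sum_{k\geq k_0}\bQ(R_k\cap F_k)=\int\sum_{k\geq k_0}1_{R_k}e_k\,d\bQ\leq\eta,\qquad\sum_{k\geq k_0}\bQ(R_k\setminus R_{k+1})\leq2\eta .
\end{equation}
Also $\bQ(R_k\,\triangle\,\cP)\leq4\eta$ for every $k$. When $\omega$ and the times are fixed, we regard $R_k$ as a subset of $M$. It is a union of atoms of $\cQ_{n_k}$ which does not depend on the layer $k$, so Lemma \ref{LmKick} applies to it.

\subsection{The top level}
Let $\theta>0$ be small and let $K>k_0$ be large. Put $m=2n_K^7$ and $N=25\lfloor\theta m\rfloor$. From now on we replace $Z^\pm_{K+1}$ by $\cQ_N(x_{\pm m})$ in the configurations \eqref{ConfP}, \eqref{ConfM} of level $K$. Let $F^{\rm top}$ be the union of their failure sets, with $A=68$.

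The data now satisfy $H(D)\leq C\theta n_K^7$. Since $\cP'$ is invariant, the ergodic theorem gives $\bQ(\cP'\setminus E_t(h))\to0$ as $K\to\infty$. By Lemma \ref{LmFail},
$$\bQ(\cP'\cap F^{\rm top})\leq C\theta/h+o(1).$$
We fix $\theta<1/25$ so small that $\bQ(R_K\cap F^{\rm top})\leq2\eta$ for all large $K$.

\subsection{The descent}
For $k_0\leq k\leq K$ let $\kappa_k^\pm$ be the kernels from $Z_k^\pm$ to $Z_{k+1}^\pm$ given by Lemma~\ref{LmKick} for the two configurations and the set $R_k$. Let $\eps_k$ be the sum of the two norms estimated there. By \eqref{Stop} and the choice of $\theta$, we have $\bE\sum_{k=k_0}^K\eps_k=O(\eta)$.

Markov kernels and passage to marginals do not increase the $\ell^1$ norm. The data in \eqref{ConfM} contain both $Z_k^+$ and $Z_{k_0}^+$. Hence
\begin{align*}
\big\|[Z_{k+1}^-,Z_{k+1}^+]_{R_k}-\kappa_k^-\kappa_k^+[Z_k^-,Z_k^+]_{R_k}\big\|&\leq\eps_k,\\
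\big\|[Z_{k+1}^-,Z_{k_0}^+]_{R_k}-\kappa_k^-[Z_k^-,Z_{k_0}^+]_{R_k}\big\|&\leq\eps_k .
\end{align*}
We chain these inequalities from $k=K$ down to $k=k_0$. Passing from $R_{k+1}$ to $R_k$ costs $\mu(R_k\setminus R_{k+1})$, and the sum of these costs is controlled by \eqref{Stop}. Let $\kappa^\pm$ be the composition of the kernels $\kappa_k^\pm$. With errors of expected norm $O(\eta)$ we obtain
\begin{align*}
[Z_{K+1}^-,Z_{K+1}^+]_{R_K}&\approx\kappa^-\kappa^+[Z_{k_0}^-,Z_{k_0}^+]_{R_{k_0}},\\
[Z_{K+1}^-,Z_{k_0}^+]_{R_K}&\approx\kappa^-[Z_{k_0}^-,Z_{k_0}^+]_{R_{k_0}}.
\end{align*}
The kernels $\kappa^-$ and $\kappa^+$ act on different coordinates, so they commute. Apply $\kappa^+$ to the second line, compare with the first, and replace $R_K$ by $\cP$. This gives, for all large $K$,
$$\bE\Big\|\big[\cQ_N(x_{-m}),\cQ_N(x_m)\big]_\cP-\kappa^+\big[\cQ_N(x_{-m}),Z_{k_0}^+\big]_\cP\Big\|=O(\eta).$$
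By the Markov inequality and Fatou's lemma, with probability $1-O(\sqrt\eta)$ this norm is at most $\sqrt\eta$ for infinitely many $K$. On that event the condition of Definition \ref{DefFM} holds with error $\sqrt\eta$ and with $b=n_{k_0}^3$, $j=j_{k_0}^+$, $L=\lceil1/\theta\rceil$. Letting $\eta\to0$, we see that for each fixed error this condition holds with probability one. Theorem \ref{ThFM} is proven. \qed

\part{Bernoulli property}
\label{PtB}

\section{Proof of Theorem \ref{ThB}}

In this section $f$ is a fixed $C^2$ map with finite memory and $\mu(\cP)>0$. We work on the invariant set $\cP$, and ``in the mean'' refers to integration over $\cP$.

\subsection{Conditioning on the past}
Let $\Pi$ be the Pinsker $\sigma$-algebra of $f|_\cP$. Fix a grid $\alpha$. Let $\cF$ be generated by $\Pi$ and the symbols $\alpha(x_i)$, $i\leq0$, and let $\nu_x$ be the conditional measures given $\cF$. We use two standard facts.

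First, $\bigcap_{m\geq0}f^m\cF=\Pi$, by the Rokhlin--Sinai theory (see \cite[Chapter 18]{Gla}).

Second, the measures $\nu_x$ are averages of conditional measures which are absolutely continuous on unstable manifolds. Indeed, let $\xi$ be a measurable partition of $\cP$ subordinate to the unstable manifolds. Its conditional measures are absolutely continuous with respect to the leaf volume, and every set of $\Pi$ is a union of unstable manifolds up to a null set; see \cite{Pes} and \cite[Theorems A and B]{LY}. By \eqref{Bdry} and the Borel--Cantelli lemma, almost every $x$ satisfies $d(x_{-i},\partial\alpha)\geq i^{-2}$ for all large $i$. Hence a neighborhood of $x$ in its unstable manifold has the same $\alpha$-past as $x$. So joining $\xi$ with $\cF$ cuts almost every atom of $\xi$ into countably many pieces, up to a null set, and this preserves absolute continuity.

We now define a smoothing operator $\Gamma_N$ on measures. For an atom $Q$ of $\cQ_{5N}$ let $\hat Q$ be the concentric cube with side $2^N+1$ times larger. The operator $\Gamma_N$ spreads the mass of $Q$ uniformly over $\hat Q$ if $\hat Q$ lies in one simplex $U_i$, and uniformly over $Q$ otherwise. The measure $\Gamma_N\nu$ depends only on the masses which $\nu$ gives to the atoms of $\cQ_{5N}$, and its density is constant on these atoms. Moreover $\Gamma_N\mu\leq2\mu$, and $\Gamma_N(\mu|_\cP)\to\mu|_\cP$ in total variation.

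Let $\cR(N,L)=\bigvee_{t=0}^{LN}f^{-t}\cQ_N$. The following lemma is proven in Section \ref{ScLeaf}.

\begin{lemma}
\label{LmLeaf}
For each $L$,
$$\lim_{N\to\infty}\int_\cP\ \sum_{B\in\cR(N,L)}\big|\nu_x(B)-\Gamma_N\nu_x(B)\big|\,d\mu(x)=0 .$$
\end{lemma}

\subsection{Equidistribution at exponentially small scales}
Fix $\eta>0$ and take $b,j,L$ and $N,m,\kappa$ from Definition \ref{DefFM}. Put $N_1=N/5$ and $N_2=N/25$. Below, $o(1)$ refers to $N\to\infty$ with $\eta$ fixed. Let
$$Z=\cQ_{N_1}(x_{2m}),\qquad Y=\cQ_b(x_{m+j}).$$
We keep the letter $\kappa$ for the kernel obtained by passing from $\cQ_N$ to $\cQ_{N_1}$. For a measure $\nu$ let $\cL\nu$ be the law of $Z$ under $\nu$ minus the image under $\kappa$ of the law of $Y$. The map $\cL$ is linear and has norm at most $2$. Shifting time by $m$ in \eqref{EqFM} gives
$$\sum_{Q\in\cQ_N}\big\|\cL(\mu|_{Q\cap\cP})\big\|\leq\eta .$$

Write $\Gamma_{N_1}\nu_x=g_x\mu$. The function $g_x$ is constant on the atoms of $\cQ_N$. The mean $\bar g=\int_\cP g_x\,d\mu(x)$ is the density of $\Gamma_{N_1}(\mu|_\cP)$. So $\bar g\leq2$, and the integral of $\bar g$ over $M\setminus\cP$ is $o(1)$. Therefore $\|\cL(g_x\mu)\|\leq2\eta+o(1)$ in the mean. For large $N$ both $Z$ and $Y$ are determined by $\cR(N_1,10L)$. By Lemma \ref{LmLeaf}, we also have $\|\cL\nu_x\|\leq2\eta+o(1)$ in the mean.

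Since $b$ and $j$ are fixed, the reverse martingale theorem shows that the law of $Y$ given $\cF$ is $o(1)$-close in the mean to its law given $\Pi$. Let $\pi_x$ be the image of the latter law under $\kappa$. We have proven that
\begin{equation}
\label{Equi}
\int_\cP\big\|\nu_x(Z\in\cdot)-\pi_x\big\|\,d\mu(x)\leq2\eta+o(1),
\end{equation}
where $x\mapsto\pi_x$ is $\Pi$-measurable.

\subsection{The Pinsker algebra is atomic}
Let $\mu_x$ be the conditional measures given $\Pi$. By convexity, \eqref{Equi} also holds with $\mu_x$ in place of $\nu_x$. It follows that $\bar\pi=\int_\cP\pi_x\,d\mu$ is within $2\eta+o(1)$ of the law of $Z$ under $\mu|_\cP$. Hence the atoms $Q\in\cQ_{N_1}$ with $\bar\pi(Q)>2\mu(Q)$ have total $\bar\pi$-mass at most $4\eta+o(1)$.

Let $1/\Delta$ be the least positive value of $\mu(Q\cap\cP)$ for $Q\in\cQ_b$. It does not depend on $N$. By the definition of $\pi_x$ we have $\pi_x\leq\Delta\bar\pi$. So $\pi_x(Q)\leq2\Delta\mu(Q)$ for all the remaining atoms $Q\in\cQ_{N_1}$. Using the invariance of $\Pi$, we get
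$$\int_\cP\ \sum_{Q\in\cQ_{N_1}}\big(\mu_x(Q)-2\Delta\mu(Q)\big)_+\,d\mu(x)\leq6\eta+o(1).$$
Let $N\to\infty$. We conclude that the part of $\mu_x$ which is singular with respect to $\mu$ has mass at most $6\eta$ in the mean. Since $\eta$ is arbitrary, almost every $\mu_x$ is absolutely continuous. As $\mu_x$ is carried by a single atom of $\Pi$, that atom has positive measure.

Thus $\Pi$ is generated by at most countably many sets $\Lambda_i$ of positive measure. The map $f$ permutes them and preserves $\mu$, so each of them is periodic.

\subsection{The very weak Bernoulli property}
Choose $L'$ so that $2m\leq\eta L'N_2$ for all admissible $N$, and let
$$V=\big(\alpha(x_t):\ 2m\leq t\leq2m+L'N_2\big).$$
Since $\cF\subset f^{-2m}\cF$, the measure $f_*^{2m}\nu_x$ is an average of measures $\nu_{x'}$, and in the mean $x'$ is distributed according to $\mu|_\cP$. We apply Lemma \ref{LmLeaf} with $N_2$ and $L'$ to these measures. The measure $\Gamma_{N_2}f_*^{2m}\nu_x$ depends only on the law of $Z$ under $\nu_x$. So the law of $V$ given $\cF$ is $o(1)$-close in the mean to the image of the law of $Z$ given $\cF$ under a Markov kernel which does not depend on $x$.

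By \eqref{Equi}, the law of $V$ given $\cF$ is therefore within $2\eta+o(1)$, in the mean, of a $\Pi$-measurable law. Consequently
\begin{equation}
\label{VWB}
\int_\cP\big\|\nu_x(V\in\cdot)-\mu_x(V\in\cdot)\big\|\,d\mu(x)\leq4\eta+o(1).
\end{equation}

Let $\Lambda$ be an atom of $\Pi$, of least period $p$. The symbols omitted from $V$ make up a proportion at most $\eta$ of the time interval $[0,2m+L'N_2]$. So by \eqref{VWB}, on $\Lambda$, the itinerary on this interval conditioned on the past can be coupled with the unconditioned itinerary at mean normalized Hamming distance at most $\eta+(4\eta+o(1))/\mu(\Lambda)$. Since $\eta$ is arbitrary, the partition $\bigvee_{i=0}^{p-1}f^i\alpha$ is very weak Bernoulli for $f^p|_\Lambda$.

This holds for every grid $\alpha$. By Ornstein's theorems \cite{Orn}, a very weak Bernoulli partition generates a Bernoulli factor, and an increasing join of Bernoulli factors is Bernoulli. Hence $f^p|_\Lambda$ is Bernoulli. \qed

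\part{Technical lemmas}

\section{Moving averages}
\label{ScMoving}

\begin{proof}[Proof of Lemma \ref{LmMoving}]
Let
$$B_k=\Big\{y:\ \sum_{i=0}^{\ell-1}I(y_i)<\frac{\ell\,\bar I(y)}2\ \text{ for some }\ell\geq\ell_k\Big\}.$$
These sets decrease, so $\sum_k\mu(B_k\setminus B_{k+5})\leq5$. By the Borel--Cantelli lemma, for almost every $x$ and all large $k$ the point $x_{t_k}$ does not lie in $B_k\setminus B_{k+5}$.

We may assume that $\bar I(x)>0$. Let $k$ be large and let $\ell\geq\ell_{k+5}=n_k^{16}$. Then $\ell\geq10|t_k|$, so the interval $[t_k,t_k+\ell)$ contains $[\ell/10,9\ell/10)$. By the ergodic theorem at the point $x$, the sum of $I(x_i)$ over the latter interval is $(4/5+o(1))\ell\bar I(x)$. Since $I\geq0$, this shows that $x_{t_k}\notin B_{k+5}$ for all large $k$. Hence $x_{t_k}\notin B_k$ for all large $k$.
\end{proof}

\section{Small translations of unstable manifolds}
\label{ScLeaf}

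\begin{proof}[Proof of Lemma \ref{LmLeaf}]
By convexity and dominated convergence, it suffices to prove the statement for a single typical conditional measure $\nu$ which is absolutely continuous on an unstable manifold. Away from the boundaries of the simplices, $\Gamma_N$ differs by $O(2^{-N})$ in total variation from an average of translations by vectors $v$ with $|v|_\infty\leq2^{-4N}$. So it is enough to show that, uniformly in such $v$,
\begin{equation}
\label{Transl}
\sum_{B\in\cR(N,L)}\big(\nu(B)-\nu(y:\ y+v\in B)\big)_+\to0 .
\end{equation}
Put $T=LN$, $r=2^{-2N}$, $s=2^{-3N}$ and $K=2^{N/100}$.

\smallskip
{\bf Step 1. Regular points.}
Fix $\delta>0$. Take a compact piece $W$ of the unstable manifold, disjoint from the boundaries of the simplices, and a continuous function $g\geq0$ on $W$ with $\|\nu-g\,\vol\|\leq\delta$. Here $\vol$ is the leaf volume. There is a compact set $G$ in the interior of $W$, with $\nu(G)\geq1-2\delta$, such that the following hold for all $z\in G$ and all large $N$.

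First, $d(z_t,\partial\cQ_N)\geq2^{-3N/2}$ for $0\leq t\leq T$. This follows from \eqref{Bdry} and the Borel--Cantelli lemma.

Second, let $E^u\oplus E^{cs}$ be the Oseledets splitting into the directions with positive and with non-positive exponents. Then $T_zW=E^u(z)$. There are Lyapunov inner products at the points $z_t$, $0\leq t\leq T$, for which the splitting is orthogonal and whose norms satisfy $|\cdot|\leq|\cdot|_t\leq K|\cdot|$. In these norms $Df$ expands $E^u$ by at least $e^{3\eps}$ and expands $E^{cs}$ by at most $e^\eps$. Here $\eps>0$ is fixed and so small that $e^{\eps T}\leq K$. See \cite[Chapter 3]{BP}.

Let $J(z)$ be the Jacobian of $Df^T$ on $E^u(z)$.

\smallskip
{\bf Step 2. Graph transform.}
We claim that, uniformly in $z\in G$ and $v$, there is a disc $\Sigma(z,v)$ with the following properties. In exponential coordinates at $z_T$ it is a graph of slope $o(1)$ over a domain in $E^u$ which contains the ball of radius $r$, and it passes within $o(s)$ of $z_T$. Moreover:
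\begin{itemize}
\item[(i)] if $y\in W+v$ and $d(y_t,z_t)\leq2r$ for $0\leq t\leq T$, then $y_T\in\Sigma(z,v)$, and the Jacobian of $f^T|_{W+v}$ at $y$ is $(1+o(1))J(z)$;
\item[(ii)] each point of $\Sigma(z,v)$ within $s$ of $z_T$ equals $y_T$ for some $y\in W+v$ with $d(y_t,z_t)\leq r$ for $0\leq t\leq T$.
\end{itemize}

To prove this, use exponential coordinates at the points $z_t$ with the norms $|\cdot|_t$, and work in boxes of radius $K^2r$. There the derivative of $f$ differs from its value at the center by at most $CK^3r\leq2^{-3N/2}$. In the first box $W+v$ is a graph over the ball of radius $K^2r$ in $E^u$. Its slope is at most $2^{-N}$, and its height over the origin is at most $CK2^{-4N}$.

By the inequalities of Step 1, the image of such a graph, cut to the next box, is again a graph of slope at most $2^{-N}$. The map expands the $E^u$-coordinate along it, and the height is multiplied by at most $e^{2\eps}$. So all heights are at most $CK^32^{-4N}=o(s/T)$. Let $\Sigma(z,v)$ be the last graph.

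An orbit as in (i) stays in the boxes, and hence on the graphs. The tangent planes of the graphs make Riemannian angles $O(K2^{-N})$ with $E^u(z_t)$. So at each step the two Jacobians agree up to a factor $1+O(K2^{-N})$, which proves (i). A point as in (ii) has preimages on all the graphs, and their $E^u$-coordinates are at most $Ks+o(s)$, which is $o(r)$. This proves (ii).

\smallskip
{\bf Step 3. Double counting.}
For $y\in W$ and $z\in G$ write $y\sim z$ if $d(f^t(y+v),z_t)\leq r$ for $0\leq t\leq T$ and $d(f^T(y+v),z_T)\leq s$. Let $\sigma$ be the volume of a Euclidean ball of radius $s$ and dimension $\dim W$, and put
$$\rho(z,y)=1_{y\sim z}\,J(z)/\sigma .$$
By (i) and (ii), $\int_W\rho(z,y)\,dy=1+o(1)$ for every $z\in G$.

Suppose now that $y\sim z'$. If also $y\sim z$, then $d(z_t,z'_t)\leq2r$ for $0\leq t\leq T$. By (i), applied to $z'$ and the zero vector, $J(z)=(1+o(1))J(z')$ and $z_T$ lies in $\Sigma(z',0)$. Also $z_T$ lies in the ball of radius $s$ around $f^T(y+v)$. Hence $\int_G\rho(z,y)\,dz\leq1+o(1)$ for every $y\in W$.

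If $y\sim z$, then $g(z)\leq g(y)+o(1)$. By Step 1, the points $y+v$ and $z$ also lie in the same atom of $\cR(N,L)$. So for every atom $B$
\begin{align*}
\int_{B\cap G}g(z)\,dz&\leq(1+o(1))\int_{B\cap G}\int_W\rho(z,y)\,g(z)\,dy\,dz\\
&\leq(1+o(1))\int_{\{y\in W:\ y+v\in B\}}\big(g(y)+o(1)\big)\,dy,
\end{align*}
uniformly in $B$. Summing over $B$, we find that the left hand side of \eqref{Transl} is at most $4\delta+o(1)$. Since $\delta$ is arbitrary, the lemma is proven.
\end{proof}

\end{document}
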